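\documentclass[12pt,reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\dive}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{\bf A polygonal Faber--Krahn inequality\\ for attractive Robin Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $E_1(\Omega,\alpha)$ be the lowest eigenvalue of the Laplacian on a planar domain $\Omega$ with the boundary condition $\partial_\nu u=\alpha u$, $\alpha>0$. We prove that there is an absolute constant $N_0$ such that, for all $N\ge N_0$ and all $\alpha>0$, the regular $N$-gon is the unique maximizer of $E_1$ among convex polygons of given area $A$ with at most $N$ sides. For every $N\ge4$ the same holds if $\alpha\sqrt A$ lies outside a compact subinterval of $(0,\infty)$ which does not depend on $N$. The main tool is an inclusion--exclusion inequality, valid at every coupling, which bounds the Robin energy of a convex polygon by energies of the infinite sectors at its vertices.
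\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain with area $|\Omega|$ and perimeter $|\partial\Omega|$. For $\alpha>0$ put
\[
E_1(\Omega,\alpha):=\min_{0\ne u\in H^1(\Omega)}\frac{\int_\Omega|\nabla u|^2-\alpha\int_{\partial\Omega}u^2}{\int_\Omega u^2}<0 .
\]
This is the first eigenvalue of $-\Delta$ with the attractive Robin condition $\partial_\nu u=\alpha u$, where $\nu$ is the outward normal. We ask which convex polygon with given area and a given number of sides makes $E_1$ largest. The question is the Robin counterpart of the polygonal Faber--Krahn problem of P\'olya and Szeg\H{o} \cite{ps}, and the expected answer is the regular polygon.

Without a restriction on the number of sides, the problem goes back to Bareket \cite{bar}, who conjectured that the disk is optimal. Annuli do better for large $\alpha$ \cite{fk}, and the coupling at which the disk stops being optimal among all planar domains was found in \cite{dsz}. For weak coupling in higher dimensions see \cite{gkp,nine}. If the perimeter is fixed instead of the area, the disk is optimal for every $\alpha$ \cite{afk}, and so is the ball in higher dimensions \cite{nine,zhao}. For polygons, partial results on triangles were obtained in \cite{klv}, local and asymptotic results on quadrilaterals in \cite{cls}, and regular polygons were compared with each other in \cite{cc}.

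For large $\alpha$ the eigenvalue is governed by Robin Laplacians on the tangent cones of $\Omega$ \cite{bp,lp}, and these have isoperimetric properties of their own. Khalile and Lotoreichik \cite{kl} proved an optimality property of circular cones in $\R^3$. Pankrashkin and Vogel \cite{pv} computed the asymptotics of the eigenvalues on sharp cones and observed that round cross-sections maximize the leading term. For a convex polygon with smallest angle $2\theta$ one has $E_1\sim-\alpha^2/\sin^2\theta$ \cite{lp}, which favors equiangular polygons. However, the side lengths enter only through exponentially small tunneling terms \cite{hp,kh}, and the asymptotics is not uniform in the polygon. So it does not identify the maximizer at any fixed $\alpha$.

We replace the asymptotic reduction to cones by an inequality which holds at every coupling. It leads to the following result.

\begin{theorem}\label{thm}
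There are absolute constants $N_0$ and $\alpha_0$ with the following property. Let $N\ge4$ and $\alpha>0$, let $\Omega$ be a convex polygon of area $A$ with at most $N$ sides, and let $P_N$ be the regular $N$-gon of area $A$. Assume that
\[
N\ge N_0\qquad\text{or}\qquad \alpha\sqrt A\ge\alpha_0\qquad\text{or}\qquad \alpha\sqrt A\le\sqrt\pi .
\]
Then $E_1(\Omega,\alpha)\le E_1(P_N,\alpha)$, with equality only if $\Omega$ is congruent to $P_N$.
\end{theorem}

For $N\ge N_0$ this solves the problem for all couplings. In the limit $N\to\infty$ the statement becomes Bareket's inequality for convex planar domains, with no restriction on $\alpha$. The theorem does not settle the problem for every $N$: it leaves open the finitely many values $4\le N<N_0$ when $\sqrt\pi<\alpha\sqrt A<\alpha_0$. We do not compute $N_0$ and $\alpha_0$, and we do not treat non-convex polygons.

The proof is variational. We build one function on each infinite sector of $\Omega$ from the ground state of $P_N$, and take the maximum of these functions. That ground state is not explicit, so we control it through maximum principles. Since $\Omega$ has a longer boundary than $P_N$, the test function must also have different amplitudes along different sides. We make them affine in the support numbers, following the idea of Gage's proof of his curvature inequality \cite{gage}. The steps are described in Subsection~\ref{ss-scheme}, and two proofs are postponed to the appendices.

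\section{Preparations for the proof}

\subsection{Normalization}

Put $\gamma:=\pi/N$ and $\tau:=\tan\gamma$. As $E_1(k\Omega,\alpha/k)=k^{-2}E_1(\Omega,\alpha)$, we can rescale so that the eigenvalue of $P_N$ is $-1$. Denote by $\beta$ the rescaled coupling and by $r$ the inradius of the rescaled $P_N$. Then $\beta r=\alpha\sqrt{A/(N\tau)}$ and $\pi\le N\tau\le4$. Set
\[
Q_\Omega(u):=\int_\Omega\big(|\nabla u|^2+u^2\big)-\beta\int_{\partial\Omega}u^2 .
\]
A \emph{counterexample} is a convex polygon $\Omega$ with at most $N$ sides, not congruent to $P_N$, such that $|\Omega|=N\tau r^2$ and $Q_\Omega\ge0$. We have to exclude counterexamples.

\begin{lemma}\label{lem-apriori}
If $\Omega$ is a convex polygon with $Q_\Omega\ge0$, then $\beta|\partial\Omega|\le|\Omega|$, and each exterior angle $2\gamma'$ satisfies $\cos\gamma'\ge\beta$. In particular, $\beta\le\cos\gamma<1$.
\end{lemma}

\begin{proof}
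First test with $u=1$. Then take $u(z)=e^{n\cdot z}$, where $n$ is the outward unit bisector at the vertex. Here $Q_\Omega(u)=\int_{\partial\Omega}(n\cdot\nu-\beta)u^2$ and $n\cdot\nu\le\cos\gamma'$.
\end{proof}

\subsection{Ground state of the regular polygon}

Place $P_N$ so that $\Theta:=\{(x,y):0<y<\tau x,\ x<r\}$ is a fundamental triangle of its symmetry group. Let $U>0$ be the ground state with $U(0)=1$, and put $w:=\log U$. In Appendix~\ref{appa} we prove:

\begin{lemma}\label{lem-U}
One has $U\in C^2(\overline{P_N})$, and in $\overline\Theta$
\[
0\le w_{xx}\le w_{yy},\qquad U_{yy}\le U_{xx},\qquad U_{xy}\ge0,\qquad xU_y\ge yU_x .
\]
\end{lemma}

On $(0,r]$ define
\[
f(x):=U(x,0),\quad \eta:=\frac{f'}{f},\quad q:=1-\frac{f''}{f}=\frac{U_{yy}(x,0)}{f(x)},\quad p:=q-\frac{\eta}{x}.
\]
By Lemma~\ref{lem-U} and the boundary conditions on $\partial\Theta$,
\begin{gather}
w_x\le\beta,\qquad yf'(x)/x\le U_y\le\tau U\quad\text{in }\Theta,\label{Uy}\\
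\eta/x\le q\le\tfrac12,\qquad 0\le\eta'\le q,\qquad \eta\le\eta(r)=\beta,\qquad 1-\eta^2=q+\eta'\le2q.\label{eta}
\end{gather}
Moreover, $qf$ is nondecreasing, because $U_{xy}\ge0$ vanishes at $y=0$. From $f''\ge f/2$ we get
\begin{equation}\label{growth}
f(x+s)\ge f(x)\cosh\frac{s}{\sqrt2}\ \ (s\ge0),\qquad 2f'^2\ge f^2-1,\qquad \sqrt2\,\eta\ge\tanh\frac{x}{\sqrt2}.
\end{equation}
Integrals of functions of $x$ alone are taken over $(0,r)$ unless indicated otherwise.

Consider the form $\fb(v,\tilde v):=\int_\Theta(v_x\tilde v_x+v\tilde v)-\beta\int_{x=r}v\tilde v\dd y$. The equation for $U$ reads
\begin{equation}\label{weak}
\fb(U,v)=-\int_\Theta U_yv_y\qquad\text{for all }v\in H^1(\Theta).
\end{equation}
We have $v_x\tilde v_x+v\tilde v=(v_x-\eta v)(\tilde v_x-\eta\tilde v)+(\eta v\tilde v)_x+qv\tilde v$. Integrate this, and rewrite the term on the hypotenuse using $\tau\psi(x,\tau x)=x^{-1}\int_0^{\tau x}(y\psi)_y\dd y$. The result is
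\begin{equation}\label{brep}
\fb(v,\tilde v)=\int_\Theta\Big[(v_x-\eta v)(\tilde v_x-\eta\tilde v)+p\,v\tilde v-\frac{\eta y}{x}(v\tilde v)_y\Big].
\end{equation}
Put $\cB:=\fb(f,f)=\tau\int xpf^2$ and $\cC:=\int_\Theta U_y^2>0$.

\begin{lemma}\label{lem-BC}
The following assertions hold.
\begin{itemize}
\item[(a)] $\int_\Theta(U_y-yf'/x)^2\le\cC-\cB$ and $e^{-2\tau^2r}\cC\le\cB\le\cC$.
\item[(b)] $\cB^2/\cC\le\frac23\tau\int\eta f^2$.
\item[(c)] If $N\to\infty$ and $r$ converges in $(0,\infty)$, then $\int p\to0$ and $\|f-I_0\|_{C^1[0,r]}\to0$, where $I_0$ is the modified Bessel function.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By \eqref{weak} we have $\fb(U,f)=0$. By \eqref{brep} and \eqref{Uy} this gives
\begin{equation}\label{BU}
\cB\le\int_\Theta pfU=\int_\Theta\frac{yf'}{x}U_y\le\cC .
\end{equation}
The first inequality follows, since $(U_y-yf'/x)^2\le U_y(U_y-yf'/x)$. The ground state representation gives $\cB=\int_\Theta U^2|\nabla(f/U)|^2\ge\int_\Theta(f/U)^2U_y^2$, and $U\le e^{\tau^2r}f$ by \eqref{Uy}.

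(b) Insert $\int_0^{\tau x}(U-f)\dd y=\int_0^{\tau x}(\tau x-y)U_y\dd y$ into the equality in \eqref{BU}. Then $\cB=\int_\Theta U_y\,[\tau f'-qf(\tau x-y)]$. The Cauchy--Schwarz inequality, applied with the positive part of the bracket, yields $\cB^2/\cC\le\frac13\tau^3\int\eta^3f^2/q$. Finally, $\tau^2\eta^2\le1-\eta^2\le2q$ because $\eta\le\cos\gamma$.

(c) We have $\int xpf^2\le\cC/\tau\le\tau\int_\Theta U^2\to0$ and $0\le p\le\frac12$. The functions $f$ are bounded in $C^2$ and satisfy $(xf')'=xf-xpf$ and $f(0)=1$. Hence their only limit point is $I_0$.
\end{proof}

\subsection{One-dimensional profiles}\label{ss-prof}

We will also need the \emph{Bessel case}, in which $f:=I_0$ on $[0,r]$ and $\beta:=\eta(r)$. There $q=\eta/x\le\frac12$ and $p=0$, the function $\eta$ is strictly increasing, and \eqref{growth} holds. The definitions of this subsection apply to both choices of $f$.

Extend $f$ by $1$ to $x\le0$, and put
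\[
L:=\artanh\beta,\quad x_0:=r-L,\quad g:=\cosh\big((x-x_0)_+\big),\quad b:=f-g,\quad \chi:=g'-\eta g .
\]
Since $(\artanh\eta)'\le1$, we have $x_0\ge0$ and $g'/g\le\eta$. Hence $0\le b\le f-1\le\sqrt2f'$ and $0\le b'\le f'$. For $0\le a<1$ the \emph{profile}
\[
F_a:=f-ab=(1-a)f+ag
\]
equals $1$ for $x\le0$, is strictly increasing on $[0,r]$, and satisfies there
\begin{equation}\label{prof}
F_a-F_a''=(1-a)qf+a1_{x<x_0}\ge0,\quad 0\le F_a'\le\beta F_a,\quad F_a'(r)=\beta F_a(r).
\end{equation}
Let $e(F):=\int(F'^2+F^2)-\beta F(r)^2=\int[(F'-\eta F)^2+qF^2]$. Then
\begin{equation}\label{e012}
e(F_a)=e_0-2e_1a+e_2a^2,\qquad e_0-2e_1+e_2=e(g)=r-L,
\end{equation}
where $e_0=\int qf^2$, $e_1=\int qfb\ge0$ and $e_2=e(b)\ge0$. We also set
\[
G:=\int\frac{b^2}{x},\qquad G_0:=\int_0^{x_0}\frac{b^2}{f'},\qquad \Lambda:=\int(r-x)(b'^2+b^2),\qquad Y:=\int x\chi^2 .
\]

\begin{lemma}\label{lem-bessel}
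In the Bessel case $Y=re_2-\Lambda$. If in addition $e_0\ge r$, then $2G<\Lambda+rL$ and
\begin{equation}\label{bes}
G+\frac{R-r}{r}G_0<\Lambda+RL\qquad\text{for }r\le R\le r^2/\beta .
\end{equation}
\end{lemma}

\begin{proof}
As $xq=\eta$, integration by parts gives
\[
Y=\int x(b'-\eta b)^2=\int x(b'^2+b^2)-\beta rb(r)^2=re_2-\Lambda .
\]
The quotient $e_0/r=I_0^2-I_1^2-I_0I_1/r$ is the mean of the increasing function $I_0I_1/x$, and it is below $0.86$ at $r=2$. So $e_0\ge r$ implies $r>2$, $\beta>0.69$ and $rL>1.6$. We have $\Lambda\ge\int(r-x)(b^2)'=\int b^2$, and $b\le I_0-1\le x^2/3$ on $[0,2]$. Splitting the integral $G$ at $x=2$ gives $2G\le\Lambda+\frac89$. It remains to show that
\begin{equation}\label{G0}
\frac{R-r}{r}G_0\le(R-r)L+\frac\Lambda2 .
\end{equation}
Put $b_0:=b(x_0)$. On $[0,x_0]$ we have $b=f-1$, so \eqref{growth} gives $G_0\le\int_0^{b_0}\frac{2s}{s+2}\dd s$. If $b_0\le2$, then $G_0\le4-4\log2<rL$, and \eqref{G0} holds.

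Let $b_0>2$. Then $x_0>2.3$, since $I_0(2.3)<3$. The function $r\mapsto x_0=r-\artanh\eta(r)$ is nondecreasing, $\eta(3.5)>0.84$ and $\artanh0.84>1.22$. Hence $r>3.5$, $\beta>0.84$ and $L>1.22$, so that $\beta L^2(1+L/2)>2$. Splitting the integral $\Lambda$ at $x_0$ shows $\Lambda\ge(L+L^2/2)b_0^2$. Therefore
\[
\frac{R-r}{r}G_0\le(R-r)\frac{2b_0}{r}\le(R-r)\Big(L+\frac{b_0^2}{r^2L}\Big)\le(R-r)L+\frac{b_0^2}{\beta L},
\]
and the last term is at most $\Lambda/2$.
\end{proof}

\subsection{Support numbers}\label{ss-supp}

Write a convex polygon as $\Omega=\bigcap_i\{z:z\cdot\nu_i<h_i\}$. Here the unit normals $\nu_i$ are in cyclic order, $2\gamma_i\in(0,\pi)$ is the angle between $\nu_i$ and $\nu_{i+1}$, and all the lines touch $\overline\Omega$. Sides of length zero are allowed, so we may add support lines. For a vector $k=(k_i)$ put
\[
\ell_i(k):=\frac{k_{i+1}-k_i}{\sin2\gamma_i}+\frac{k_{i-1}-k_i}{\sin2\gamma_{i-1}}+(\tan\gamma_{i-1}+\tan\gamma_i)k_i,\qquad \mathcal A(k):=\frac12\sum_ik_i\ell_i(k).
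\]
These are the signed side lengths and the signed area associated with the support numbers $k$. The map $\ell$ is symmetric. Identifying scalars with constant vectors, define
\[
T:=\sum_i\tan\gamma_i,\qquad \av{k}:=\frac1{2T}\sum_i\ell_i(1)k_i,\qquad \rho:=\av h=\frac{|\partial\Omega|}{2T},\qquad h^0:=h-\rho .
\]
Summation by parts gives
\begin{equation}\label{dirichlet}
\sum_i\frac{(k_{i+1}-k_i)^2}{\sin2\gamma_i}=2T\av{k^2}-2\mathcal A(k).
\end{equation}
Extend $k$ to a function on the unit circle by solving $k''+k=0$ between the normals. Then
\begin{equation}\label{circle}
k''+k=\sum_i\ell_i(k)\delta_{\nu_i},\quad \int_0^{2\pi}k=2T\av k,\quad \int_0^{2\pi}(k^2-k'^2)=2\mathcal A(k).
\end{equation}
By Wirtinger's inequality, $\av k=0$ implies $\mathcal A(k)\le0$, with equality only for the translations $k_i=z\cdot\nu_i$. So we can define $m\in[0,\rho)$ by
\[
Tm^2:=-\mathcal A(h^0)=T\rho^2-|\Omega| .
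\]
The next lemma is a polygonal version of Bonnesen's annulus inequality \cite{bon}.

\begin{lemma}\label{lem-annulus}
The origin can be chosen so that $\max_i|h_i^0|\le m\sqrt{\max(1,T/4)}$.
\end{lemma}

\begin{proof}
By duality, $\min_z\max_i|h^0_i-z\cdot\nu_i|$ is the maximum of $\sum c_ih_i^0$ subject to $\sum c_i\nu_i=0$ and $\sum|c_i|\le1$. It is attained at an extreme point $c$, which has at most three nonzero entries. As $c$ is orthogonal to the kernel of $\ell$, we can write $c=\ell(k)$. The Cauchy--Schwarz inequality for $-\mathcal A$, applied to $h^0$ and $k-\av k$, gives
\[
\Big(\sum c_ih^0_i\Big)^2\le m^2\Big[\Big(\sum c_i\Big)^2-4T\mathcal A(k)\Big].
\]
Here $\mathcal A(k)$ is the signed area of a possibly degenerate triangle with sides $|c_i|$. If the $c_i$ have one sign, then $\mathcal A(k)\ge0$ and the bracket is at most $1$. Otherwise let $c_+$ and $c_-$ be the sums of the positive and negative parts. One of them is a side of the triangle, and the other is at least twice the corresponding height. Thus the bracket is at most $(c_+-c_-)^2+Tc_+c_-\le\max(1,T/4)$.
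\end{proof}

\subsection{Scheme of the proof}\label{ss-scheme}

Put $x_i(z):=r-h_i+z\cdot\nu_i$, $H_i:=\{x_i<r\}$ and $S_i:=H_i\cap H_{i+1}$. The bisector cuts the infinite sector $S_i$ into two halves. On the half adjacent to the side $j\in\{i,i+1\}$ we use Cartesian coordinates $(x,y)$ with $x=x_j$, in which this half is $\{x<r,\ y<x\tan\gamma_i\}$. The parts $\{y>0\}$ of the two halves form a kite $K_i$.

Choose numbers $a_i\in[0,1)$, and write $\Phi_i:=F_{a_i}(x_i)$ on $H_i$. Let $\overline\Phi_i$ be the function on $S_i$ which equals $\Phi_j$ on the half adjacent to the side $j$. It may jump across the bisector, and gradients are taken in each half separately. If $V=\overline\Phi_i$ outside a bounded set, we define
\begin{align*}
\cE_i(V):={}&\int_{K_i}\big(|\nabla V|^2+V^2\big)-\beta\int_{\partial S_i\cap\overline{K_i}}V^2\\
&+\int_{S_i\setminus K_i}\big(|\nabla V|^2+V^2-|\nabla\overline\Phi_i|^2-\overline\Phi{}_i^2\big)-\beta\int_{\partial S_i\setminus\overline{K_i}}\big(V^2-\overline\Phi{}_i^2\big).
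\end{align*}
A \emph{vertex function} is a Lipschitz function $V_i$ on $S_i$ such that $V_i\ge\max(\Phi_i,\Phi_{i+1})$ and $V_i=\overline\Phi_i$ outside a bounded set. The following reduction to sectors is proved in Appendix~\ref{appb}. It holds for both choices of $f$.

\begin{prop}\label{prop-glue}
Let $\rho\ge r$ and let $V_i$ be vertex functions. Then
\begin{gather*}
Q_\Omega\big(\max_iV_i\big)\le|\Omega|-Tr^2+2T\,\cS(a)+\sum_i\cE_i(V_i),\\
\cS(a):=\frac1{2T}\sum_i\ell_i(h-r)\big(e(F_{a_i})-r\big).
\end{gather*}
\end{prop}

The point is that the lengths $\ell_i(h-r)$ may be negative: the kites may overlap in any way and may leave $\Omega$. In Section~\ref{sec-vertex} we construct vertex functions and bound their energies. In Section~\ref{sec-end} we choose the $a_i$ so that the gain in $\cS(a)$ exceeds the cost at the vertices.

\section{Analysis near a vertex}\label{sec-vertex}

Fix $i$, and let $c^+\ge c^-$ be the numbers $1-a_i$ and $1-a_{i+1}$. Let $F^+\ge F^-$ be the corresponding profiles, and call the corresponding sides and halves of $S_i$ \emph{upper} and \emph{lower}. Write $\Phi^+$ for the function $\Phi_j$ of the upper side, and put
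\[
\Delta_i:=|a_{i+1}-a_i|,\qquad D_i:=\Delta_i^2/\sin2\gamma_i .
\]

\subsection{The cost of lying above both profiles}

Let $\fl(v):=|\nabla v|^2+v^2-1$. For $\Phi=F_a(x_j)$ and $X=\nabla\log\Phi$, Picone's identity reads
\begin{equation}\label{picone}
\fl(v)-\fl(\Phi)=\dive\big((v^2-\Phi^2)X\big)+|\nabla v-vX|^2+\Big(1-\frac{F_a''}{F_a}\Big)(v^2-\Phi^2).
\end{equation}
The next lemma holds for both choices of $f$.

\begin{lemma}\label{lem-max}
There is a number $\Sigma_i$ with
\begin{align}
\Sigma_i&\le D_i\Big[\frac{c^+}{c^-}\int\frac{qfb^2}{f'}+\frac{1-c^+}{c^-}\,G_0\Big],\label{spill1}\\
\Sigma_i&\le4D_i\int(r-x)\Big(qf+\frac1{c^+}\Big)b\qquad\text{if }c^+\ge2c^-,\label{spill2}
\end{align}
such that the following holds. Let $V\ge\overline\Phi_i$ be Lipschitz on $S_i$ and equal to $\overline\Phi_i$ outside $K_i$. Then $\max(V,\Phi^+)$ is a vertex function, and $\cE_i(\max(V,\Phi^+))\le\cE_i(V)+\Sigma_i$. The same is true for $V=\overline\Phi_i$ if one adds $2\Delta_i\tan\gamma_i\int fb$ to the right-hand side.
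\end{lemma}

\begin{proof}
The profiles are nondecreasing and ordered, so the maximum is a vertex function. It differs from $V$ only on a bounded part of the lower half. There, use \eqref{picone} with $\Phi=\Phi^+$ and $v=\min(V,\Phi^+)$, and put $\psi:=\Phi^2-v^2\ge0$. We obtain
\[
\fl\big(\max(V,\Phi^+)\big)-\fl(V)\le\dive(\psi X)+\big(1-(F^+)''/F^+\big)\psi .
\]
After integration, the lower side contributes $\int(X\cdot\nu-\beta)\psi\le0$. On the bisector $\psi=0$ if $V$ is continuous. If $V=\overline\Phi_i$, the flux through the bisector is at most the stated additional term, because the normal component of $X$ is at most $\sin\gamma_i$.

As coordinates on the lower half use the functions $x_j$ of the upper and lower sides, denoted $x<x'$. The area element is $\dd x\dd x'/\sin2\gamma_i$, and $V\ge F^-(x')$. So the remaining integral is at most
\[
\Sigma_i:=\frac{2}{\sin2\gamma_i}\iint_{0<x<x'<r}\big(F^+-(F^+)''\big)(x)\,\big(F^+(x)-F^-(x')\big)_+\dd x\dd x' .
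\]
Since $f$ is convex and $g$ is nondecreasing,
\[
F^+(x)-F^-(x')\le\Delta_ib(x)-c^-f'(x)(x'-x).
\]
Integration in $x'$ and \eqref{prof} give \eqref{spill1}. To get \eqref{spill2}, drop the negative term and use $c^+\le2\Delta_i$.
\end{proof}

\subsection{Transplanting the ground state}

Now $f=U(\cdot,0)$. Define a function $\hat a$ on $S_i$ as follows. It equals $1-c^+$ on the upper half, and $1-c^-$ on the part $\{y\le0\}$ of the lower half. On the rest of the lower half it interpolates linearly in $y$ between these values.

\begin{prop}\label{prop-vertex}
Let $a_i,a_{i+1},\bar a\in[0,\omega]$ with $\omega<1$, and put $\phi:=\bar af-\hat ab$. There is a vertex function $V_i$ with
\begin{align*}
\cE_i(V_i)\le{}&4(1-\bar a)^2\cC\Big(1-\frac{\tan\gamma_i}{\tau}\Big)+\int_{K_i}\Big[\Big(1+\frac{2\cB}{\cC}\Big)p\,\phi^2+\hat a^2\chi^2\Big]\\
&+\omega\Delta_i\tan\gamma_i\int\eta f^2+\Big(10-\frac{8\cB}{\cC}\Big)GD_i+\Sigma_i .
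\end{align*}
\end{prop}

\begin{proof}
Put $t:=\tan\gamma_i/\tau$ and $\lambda:=1-\bar a$. Let $\kappa:=t^2$ for $t\le1$ and $\kappa:=2t^2/(1+t^2)$ for $t>1$. On each half of $K_i$ set
\[
V(x,y):=f(x)-\hat a\,b(x)+\lambda\kappa\big(U(x,y/t)-f(x)\big),
\]
and set $V:=\overline\Phi_i$ elsewhere. This function is Lipschitz, since $b=O(x^2)$ at $0$, and $V\ge\overline\Phi_i$. By Lemma~\ref{lem-max} it suffices to bound $\cE_i(V)$.

Pull one half of $K_i$ back to $\Theta$ by dividing $y$ by $t$. Then $V=\lambda\kappa U+\lambda(1-\kappa)f+\phi$, and the energy of this half is $t\fb(V,V)+t^{-1}\int_\Theta V_y^2$. By \eqref{weak} and \eqref{brep} it equals $J+t\fb(\phi,\phi)+t^{-1}\int_\Theta\phi_y^2$, where
\begin{align*}
J:={}&\lambda^2\big[\kappa^2(t^{-1}-t)\cC+t(1-\kappa)^2\cB\big]+2\lambda t(1-\kappa)A_1\\
&+2\lambda\int_\Theta\Big[\kappa(t^{-1}-t)U_y-t(1-\kappa)\frac{yf'}{x}\Big]\phi_y,\qquad A_1:=\int_\Theta pf\phi .
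\end{align*}
Put $A_2:=\int_\Theta(U_y-yf'/x)\phi_y$. By Lemma~\ref{lem-BC}(a),
\begin{equation}\label{A12}
A_1^2\le\cB\int_\Theta p\,\phi^2,\qquad A_2^2\le(\cC-\cB)\int_\Theta\phi_y^2 .
\end{equation}

Let $t\le1$. Using $\cB\le\cC$ and $t(1-t^2)=2(1-t)-(1-t)^2(t+2)$, we get
\begin{align*}
J&\le\lambda^2t(1-t^2)\cC+2\lambda t(1-t^2)(A_1+A_2)\\
&\le2\lambda^2(1-t)\cC+\frac{t^2(1+t)^2}{t+2}\,\frac{(A_1+A_2)^2}{\cC}\le2\lambda^2(1-t)\cC+t\,\frac{2A_1^2+4A_2^2}{\cC}.
\end{align*}

Let $t>1$. Then $1\le\kappa\le t^2$, so by \eqref{Uy} the bracket in the last integral of $J$ is at most $(\kappa/t-t)U_y\le0$. As $\phi_y\ge0$, this integral can be dropped, and
\begin{align*}
J&\le\lambda^2\cC\big[\kappa^2(t^{-1}-t)+2t(1-\kappa)^2\big]+\frac{tA_1^2}{\cC}\\
&=-2\lambda^2\cC\,t\,\frac{t^2-1}{t^2+1}+\frac{tA_1^2}{\cC}\le2\lambda^2(1-t)\cC+\frac{tA_1^2}{\cC}.
\end{align*}

Insert \eqref{A12}, apply \eqref{brep} to $\fb(\phi,\phi)$, and return to the coordinates on $K_i$. In both cases $\cE_i(V)-4\lambda^2(1-t)\cC$ is at most
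\[
\int_{K_i}\Big[\Big(1+\frac{2\cB}{\cC}\Big)p\,\phi^2+(\phi_x-\eta\phi)^2-\frac{2\eta y}{x}\phi\phi_y+\Big(5-\frac{4\cB}{\cC}\Big)\phi_y^2\Big].
\]
On $K_i$ the function $\hat a$ depends only on $y/x$. Hence $\phi_x-\eta\phi=\hat a\chi-y\phi_y/x$, and the two middle terms add up to
\[
\hat a^2\chi^2+\frac{y^2}{x^2}\phi_y^2-\frac{2y}{x}\phi_y\,(\bar af'-\hat ab'),\qquad\text{where }|\bar af'-\hat ab'|\le\omega f' .
\]
Finally, $\phi_y=\Delta_ib/(x\tan\gamma_i)$ on the lower half of $K_i$ and $\phi_y=0$ on the upper half. So $\int_{K_i}(1+y^2/x^2)\phi_y^2\le2GD_i$ and $\int_{K_i}2yf'\phi_y/x\le\Delta_i\tan\gamma_i\int\eta f^2$. This gives the claim.
\end{proof}

\section{End of proof of Theorem \ref{thm}}\label{sec-end}

Let $\Omega$ be a counterexample. Unless stated otherwise, we describe it by exactly $N$ support lines. By convexity of the tangent, $T\ge N\tau$, with equality only if all $\gamma_i$ are equal. Therefore $|\Omega|\le Tr^2$, and the first terms in Proposition~\ref{prop-vertex} have a nonpositive sum.

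\subsection{Weak coupling}

If $\rho\ge r$, Propositions~\ref{prop-glue} and \ref{prop-vertex} with $a_i=\bar a=0$ give
\begin{equation}\label{plain}
0\le|\Omega|-Tr^2+2T(e_0-r)(\rho-r)-4\cC\,(T-N\tau)/\tau .
\end{equation}
This inequality does not use the value of $|\Omega|$.

\begin{lemma}\label{lem-weak}
Every counterexample satisfies $\rho\ge r$, $m>0$, $e_0\ge r$ and $\beta r>1$.
\end{lemma}

\begin{proof}
Suppose that $\rho<r$, and let $P':=(\rho/r)P_N$. By \eqref{Uy} we have $Q_{P'}(U)\le0$. So $E_1(P',\beta')=-1$ for some $\beta'\le\beta$, while $E_1(\Omega,\beta')\ge-1$. Apply \eqref{plain} with $(\rho,\beta')$ in place of $(r,\beta)$. It gives $m=0$ and $T=N\tau$. Thus $\Omega$ is congruent to $P'$, which has the wrong area. Hence $\rho\ge r$.

If $m=0$, then $T\rho^2=N\tau r^2$, so $\rho=r$ and $T=N\tau$. If $e_0<r$, then \eqref{plain} forces the same two equalities. They imply that $\Omega$ is congruent to $P_N$, which is excluded.

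Finally, if $\beta r\le1$, then $r^2<3$ by \eqref{growth}. As $\eta\le x/2$, we get $e_0\le\frac r2\int_0^1e^{3s^2/2}\dd s<r$, which is impossible.
\end{proof}

This proves the theorem for $\alpha\sqrt A\le\sqrt\pi$. Since $r\ge\alpha\sqrt A/2$, it remains to exclude a sequence of counterexamples with $N+r\to\infty$. We omit the index of the sequence.

\subsection{Contribution of the sides}

\begin{lemma}\label{lem-sides}
Let $\rho\ge r$ and $m>0$, with either choice of $f$. Choose the origin as in Lemma~\ref{lem-annulus}, and put
\[
\mu:=m\sqrt{\max(1,T/4)},\quad k:=\frac{h^0}{\mu},\quad R:=\rho+m,\quad s:=\frac{R-r}{2R},\quad a:=s(1-k).
\]
Then $0\le a_i\le2s=1-r/R$, and
\begin{gather}
\sum_iD_i\le2T\av{a^2},\qquad \av{a^2}=s^2\big(1+\av{k^2}\big)\le2s^2,\label{Dsum}\\
\cS(a)\le-2RLs^2-re_2\av{a^2}+4e_1Rs^2\Big(1-\frac m\mu\Big)+\frac{e_0-r}{2R}\Big(\frac{|\Omega|}{T}-r^2\Big).\label{Ssum}
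\end{gather}
\end{lemma}

\begin{proof}
We have $|k_i|\le1$ and $\av k=0$, so \eqref{Dsum} follows from \eqref{dirichlet}. Since $\sum\ell_i(h)k_i=-2Tm^2/\mu$ and $m\le R-r=2Rs$,
\[
\frac1{2T}\sum\ell_i(h-r)a_i=s\Big(\rho-r+\frac{m^2}{\mu}\Big)\ge2Rs^2-2Rs^2\Big(1-\frac m\mu\Big).
\]
The true side lengths $\ell_i(h)$ are nonnegative, and $a_i^2\le2sa_i$. Hence
\[
\frac1{2T}\sum\ell_i(h-r)a_i^2\le2s^2\Big(\rho+\frac{m^2}{\mu}\Big)-r\av{a^2}\le2Rs^2-r\av{a^2}.
\]
The definition of $m$ gives $\rho-r=2Rs^2+(|\Omega|/T-r^2)/(2R)$. Combine these three relations using \eqref{e012}.
\end{proof}

\subsection{Strong coupling}

\begin{prop}\label{prop-strong}
There is no sequence of counterexamples with $r\to\infty$.
\end{prop}

\begin{proof}
All estimates below are uniform in $N$. By \eqref{eta} and \eqref{growth},
\[
\frac1q=O(r),\qquad g\le(1-\beta^2)^{-1/2}=O(\sqrt r),\qquad e_0\ge\frac{f(r)^2-1}{2r},
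\]
and $f(r)$ grows exponentially. So any power of $r$ times $f(r)$ is $o(e_0)$. In particular $e_1\sim e_2\sim e_0$ and $G_0+Y=o(e_0/r)$. Moreover,
\[
G\le\int\frac{qfb^2}{f'}\le\sqrt2\,e_0,\qquad \int(r-x)qf^2=O(e_0).
\]
For the last estimate, note that $\int_0^{r-y}qf^2\le e_0/\cosh(y/\sqrt2)$ by \eqref{growth} and the monotonicity of $qf$, and integrate in $y$.

Lemma~\ref{lem-apriori} and \eqref{growth} give $\gamma_i\le\pi/4+O(e^{-r})$, hence $T\le4+O(e^{-r})$. They also give $R\le2\rho\le r^2/\beta=O(r^2)$. Take $a$ from Lemma~\ref{lem-sides}, and put $\sigma:=\av{k^2}\in[0,1]$. By \eqref{Ssum} and Lemma~\ref{lem-weak},
\[
\cS(a)\le-re_0s^2\big(1+\sigma+o(1)\big).
\]

Apply Proposition~\ref{prop-vertex} with $\bar a=s$ and $\omega=2s$. We have $1/c^\pm\le R/r=O(r)$. Using \eqref{spill1} if $c^+\le2c^-$ and \eqref{spill2} otherwise, we find $\Sigma_i=O(e_0D_i)$. By \eqref{Dsum}, the terms containing $G$, $\Sigma_i$ and $\chi$ therefore add up to $O(e_0s^2)$.

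As $\eta\le\cos\gamma_i$, we have $\eta\tan\gamma_i\le\sqrt{2q}=O(\sqrt r)\,q$. Also $\sum\Delta_i\le(2\pi\sum D_i)^{1/2}=O(s)$. So the terms containing $\omega$ add up to $O(\sqrt r\,e_0s^2)$.

On $K_i$ we have $\phi=(s-\hat a)f+\hat ag$, so $\phi^2\le s^2\max(k_i^2,k_{i+1}^2)f^2+8s^2fg$. The second summand contributes $o(e_0s^2)$. For the first one, Lemma~\ref{lem-BC}(b) gives
\[
\Big(1+\frac{2\cB}{\cC}\Big)\int xpf^2\le\int(xq-\eta)f^2+\frac43\int\eta f^2\le\frac43re_0,
\]
while $\sum2\tan\gamma_i\max(k_i^2,k_{i+1}^2)\le2T\min(1,2\sigma)$. Now Proposition~\ref{prop-glue} yields
\[
0\le re_0s^2\Big[-1-\sigma+\frac43\min(1,2\sigma)+o(1)\Big]\le re_0s^2\Big[-\frac16+o(1)\Big].
\]
As $s>0$, this is a contradiction.
\end{proof}

\subsection{Many sides}

It remains to consider a sequence with $N\to\infty$ and $r\to r_\infty<\infty$. By Lemma~\ref{lem-weak}, $r_\infty\ge1$. By Lemma~\ref{lem-BC}(c), $\beta$ and the constants of Subsection~\ref{ss-prof} converge to their values in the Bessel case with radius $r_\infty$, and $\int qfb^2/f'$ has the same limit as $G$. The inequality $e_0\ge r$ passes to the limit, so Lemma~\ref{lem-bessel} applies to the limit values.

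\begin{lemma}\label{lem-round}
Along such a sequence $\max_i\gamma_i\to0$ and $m\to0$.
\end{lemma}

\begin{proof}
We have $|\Omega|\to\pi r_\infty^2$, and we claim that $|\partial\Omega|\to2\pi r_\infty$. Suppose not. Add support lines so that all $\gamma_i\le1/N$. Then $T\to\pi$. By the isoperimetric inequality and Lemma~\ref{lem-apriori}, along a subsequence $\rho$ has a finite limit larger than $r_\infty$.

For the proof of the claim we use the Bessel case, with the radius $r$ defined by $I_1(r)/I_0(r)=\beta$. This radius also tends to $r_\infty$. Take $a$ from Lemma~\ref{lem-sides}. Then $\mu=m$, the number $s$ has a positive limit, and $R\le r^2/\beta+o(1)$. By \eqref{Ssum},
\[
\cS(a)\le-2RLs^2-re_2\av{a^2}+o(1).
\]
Apply Lemma~\ref{lem-max} with $V=\overline\Phi_i$. Since $p=0$, we have $\cE_i(\overline\Phi_i)=\tan\gamma_i\,(a_i^2+a_{i+1}^2)Y$, and these terms add up to $2T\av{a^2}Y$. By \eqref{Dsum}, $\max\Delta_i\to0$. So the additional terms in Lemma~\ref{lem-max} add up to $o(1)$, and $c^+/c^-\to1$ uniformly. Moreover, $(1-c^+)/c^-\le(R-r)/r$. Proposition~\ref{prop-glue}, together with \eqref{spill1}, \eqref{Dsum} and $Y=re_2-\Lambda$, gives
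\[
0\le-2RLs^2+\av{a^2}\Big(G+\frac{R-r}{r}G_0-\Lambda\Big)+o(1).
\]
As $\av{a^2}\le2s^2$, this contradicts \eqref{bes}. The claim follows.

Return to the original $N$ lines. From $\pi\le T\le|\partial\Omega|^2/(4|\Omega|)\to\pi$ we get $\sum(\tan\gamma_i-\gamma_i)\to0$, $\rho\to r_\infty$ and $m\to0$.
\end{proof}

Together with Lemma~\ref{lem-weak} and Proposition~\ref{prop-strong}, the next statement completes the proof of Theorem~\ref{thm}.

\begin{prop}
There is no sequence of counterexamples with $N\to\infty$ and bounded $r$.
\end{prop}

\begin{proof}
We may assume $r\to r_\infty$, and we use $f=U(\cdot,0)$ again. Extend $h^0$ to the circle as in \eqref{circle}, and choose the origin so that its first Fourier harmonics vanish. Its mean is zero, and $\int_0^{2\pi}[((h^0)')^2-(h^0)^2]=2Tm^2$. Put $\mu:=\|h^0\|_\infty$. Expansion in a Fourier series and $\sum_{j\ge2}(j^2-1)^{-1}=\frac34$ give
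\[
\int_0^{2\pi}(h^0)^2\le\frac{2T}{3}m^2,\qquad \mu^2\le\frac{3T}{2\pi}m^2 .
\]
By Lemma~\ref{lem-round}, the oscillation of $h^0$ between consecutive normals is $o(m)$, and $T\to\pi$. Hence $\av{(h^0)^2}\le(\frac13+o(1))m^2$.

Choose $a:=(\mu-h^0)/(2r)$, $\omega:=\mu/r\to0$ and $\bar a:=0$. Then $\max\Delta_i=o(m)$, and by \eqref{dirichlet}
\[
\av{a^2}\le\Big(\frac{11}6+o(1)\Big)\frac{m^2}{4r^2},\qquad \frac1{2T}\sum D_i\le\Big(\frac43+o(1)\Big)\frac{m^2}{4r^2}.
\]
From $|\Omega|\le Tr^2$ we get $0\le\rho-r\le m^2/(2r)$. We also have $\sum\ell_i(h-r)a_i\ge Tm^2/r$. By \eqref{circle},
\[
\sum\ell_i(h^0)(\mu-h_i^0)^2=\int_0^{2\pi}\big[h^0(\mu-h^0)^2+2(\mu-h^0)((h^0)')^2\big]=O(m^3),
\]
so $\sum\ell_i(h-r)a_i^2=O(m^3)$. As $e_0\ge r$, \eqref{e012} gives
\[
\cS(a)\le\frac{m^2}{2r}(e_0-r-2e_1)+O(m^3)=-\frac{m^2}{2r}(e_2+L)+O(m^3).
\]

Now apply Proposition~\ref{prop-vertex}. The terms containing $p$ and $\omega$ add up to $o(m^2)$. We have $\cB/\cC\to1$ by Lemma~\ref{lem-BC}(a), and $\Sigma_i\le(G+o(1))D_i$ by \eqref{spill1}. Therefore
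\[
\frac1{2T}\sum\cE_i(V_i)\le Y\av{a^2}+\frac{3G}{2T}\sum D_i+o(m^2)\le\frac{m^2}{4r^2}\big(2Y+4G+o(1)\big).
\]
Since $Y=re_2-\Lambda+o(1)$, Proposition~\ref{prop-glue} yields
\[
0\le\frac{m^2}{2r^2}\big(2G-\Lambda-rL+o(1)\big).
\]
As $m>0$, this contradicts Lemma~\ref{lem-bessel}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem-U}}\label{appa}

The function $U$ is smooth away from the vertices. Near the vertex $(r,r\tau)$, the function $Ue^{-\beta(x+\tau y)}$ satisfies homogeneous Neumann conditions on both adjacent sides of $\Theta$. It solves an equation with constant coefficients and principal part $\Delta$. The opening $\theta=\pi/2-\gamma$ is acute, so the first singular exponent $\pi/\theta$ exceeds $2$. Corner regularity \cite[Chapters 4 and 6]{gris} then gives $U\in C^2(\overline{P_N})$. At this vertex $\nabla w=(\beta,\beta\tau)$, and both $(1,0)$ and $(\cos\gamma,\sin\gamma)$ are eigenvectors of $W:=D^2w$. Since $\Delta w+|\nabla w|^2=1$, we have there
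\begin{equation}\label{vertex}
W=\tfrac12\big(1-\beta^2/\cos^2\gamma\big)\,\mathrm{Id}\ge0 .
\end{equation}

Put $\cL:=\Delta+2\nabla w\cdot\nabla$. Differentiating the equation gives $\cL W=-2W^2$. On the side $x=r$ we have $w_x=\beta$, and hence
\begin{equation}\label{side}
w_{xy}=0,\qquad \partial_xw_{yy}=0,\qquad \partial_xw_{xx}=-2\beta w_{xx}.
\end{equation}

\emph{Step 1: $W\ge0$.} Suppose that the minimum of $w_{nn}$ over $\overline{P_N}$ and all unit vectors $n$ is negative. We have $\cL w_{nn}\le0$. By \eqref{vertex} and the strong maximum principle, the minimum is attained on an open side, say $x=r$, and Hopf's lemma gives $\partial_xw_{nn}<0$ there. As $W$ is diagonal at this point, we can take $n$ to be a coordinate vector. Both choices contradict \eqref{side}. In particular, $w_y\ge0$ in $\Theta$.

\emph{Step 2: the other inequalities for second derivatives.} Let $M$ be one of the matrices $-U^2W$ and $D^2U/U$. For $0\le\varphi\le\gamma$ put
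\[
k_\varphi:=(M_{11}-M_{22})\cos2\varphi+2M_{12}\sin2\varphi .
\]
The traceless part of $W^2$ is $\Delta w$ times that of $W$, so in the first case $\dive(U^{-2}\nabla k_\varphi)=0$. In the second case $\cL k_\varphi=0$. The following properties hold in both cases.
\begin{itemize}
\item On $y=0$, by symmetry, $k_\varphi=k_0\cos2\varphi$ and $k_0$ has zero normal derivative.
\item On $y=\tau x$, by symmetry, $k_\varphi=k_\gamma\cos2(\gamma-\varphi)$ and $k_\gamma$ has zero normal derivative.
\item On $x=r$ we have $M_{12}\ge0$ and $\partial_xk_0\ge0$. Indeed, these quantities are $0$ and $2\beta U^2w_{yy}$ in the first case, and $\beta w_y$ and $0$ in the second.
\item At the origin $k_\varphi=0$. At the vertex $k_\varphi\ge0$ by \eqref{vertex}.
\end{itemize}
Suppose that the minimum of $k_\varphi$ over $\overline\Theta$ and $\varphi\in[0,\gamma]$ is negative. It is attained on $\partial\Theta$. Since $2\gamma\le\pi/2$, we may take $\varphi=\gamma$ if the point lies on the hypotenuse, and $\varphi=0$ otherwise. This contradicts Hopf's lemma; at $(r,0)$ we apply it after reflection in $y=0$. So $k_\varphi\ge0$. For $\varphi=0$ this gives $w_{xx}\le w_{yy}$ and $U_{yy}\le U_{xx}$.

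In the second case $2M_{12}=k_\gamma\sin2\gamma\ge0$ on the hypotenuse. Thus $U_{xy}/U\ge0$ on $\partial\Theta$, and hence in $\Theta$.

\emph{Step 3: $\zeta:=xw_y-yw_x\ge0$.} We have $\cL\zeta=0$, and $\zeta=0$ for $y=0$ and for $y=\tau x$. A negative minimum would lie at a point $(r,y_0)$, where Hopf's lemma gives $\partial_x\zeta=w_y-y_0w_{xx}<0$. But $\Delta w=1-\beta^2-w_y^2$ is nonincreasing in $y\ge0$ along the side. So for $0\le y\le y_0$
\[
w_{yy}(r,y)\ge\tfrac12\Delta w(r,y)\ge\tfrac12\Delta w(r,y_0)\ge w_{xx}(r,y_0).
\]
Integration gives $w_y\ge y_0w_{xx}$ at $(r,y_0)$, a contradiction. \qed

\section{Proof of Proposition \ref{prop-glue}}\label{appb}

The statement is an energy version of the Brianchon--Gram identity $\sum1_{S_i}-\sum1_{H_i}+1=1_\Omega$. For a function $v$ on a set $S$, let $\fm[v,S]$ be the measure with density $\fl(v)$ on $S$ and linear density $-\beta v^2$ on $\partial S$. Put
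\[
\fm:=\sum_i\fm[V_i,S_i]-\sum_i\fm[\Phi_i,H_i].
\]
The measure $\fm[\Phi_i,H_i]$ lives on the strip $0\le x_i\le r$ and has mass $e(F_{a_i})-r$ per unit length. Outside $K_i$, the measure $\fm[\overline\Phi_i,S_i]$ consists of two halves of such strips. The two half-strips along the side $i$ overlap over the signed length $\ell_i(h-r)$, and $|K_i|=r^2\tan\gamma_i$. Hence $\fm$ has compact support and total mass $\sum\cE_i(V_i)-Tr^2+2T\cS(a)$. With $u:=\max_iV_i$, we have to show that
\begin{equation}\label{goal}
\fm(\R^2)\ge Q_\Omega(u)-|\Omega|=\fm[u,\Omega](\R^2).
\end{equation}

\emph{A pairing of sectors and sides.} We use the elder rule of persistent homology \cite{eh}. Set $V_j:=\infty$ outside $S_j$ and $\Phi_i:=\infty$ outside $H_i$. Consider the cycle graph whose vertices are the sectors and whose edge $i$ joins $S_{i-1}$ and $S_i$. For a fixed $z\in\R^2$, insert the edges one at a time in the order of decreasing $\Phi_i(z)$, breaking ties by the index. Each edge $i$ except the last joins two components. Let $M_i(z)$ be the smaller of the maxima of $V_j(z)$ over these two components. Then $M_i\ge\min(V_{i-1},V_i)\ge\Phi_i$.

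The mean $\av{x_i(z)}$ equals $r-\rho\le0$, so the last edge has $\Phi_i=1$. By convexity of $\Omega$, the edges with $\Phi_i=\infty$ form an arc, which is empty for $z\in\Omega$. The vertices of this arc are those with $V_j=\infty$. We obtain two properties.
\begin{itemize}
\item[(i)] The list of the finite values $V_j$ consists of the values $M_i$ with $\Phi_i<\infty$ and $i$ not last, together with $u$ if $z\in\Omega$.
\item[(ii)] $M_i$ does not decrease if further edges are inserted before $i$, or if some $V_j$ increase.
\end{itemize}
Put $X_i:=\nabla\log\Phi_i$ and
\[
Z:=\sum_{i:\ 1<\Phi_i<\infty}(M_i^2-\Phi_i^2)X_i .
\]
Far out in the strip $0<x_i<r$, one of the two neighboring edges has $\Phi=1$, and the sector between it and $i$ has $V=\Phi_i$. So $M_i=\Phi_i$ there, and $Z$ has compact support.

The order of the edges changes only across the lines $x_i=0$, the lines $x_i=r$ and the curves $\Phi_i=\Phi_k\in(1,\infty)$. These curves are of class $C^1$ and have locally finite length: they are monotone graphs in the coordinates $(x_i,x_k)$, or straight lines if $\nu_i=-\nu_k$. For a fixed order, each finite $M_i$ is obtained from Lipschitz functions by maxima and minima. Hence $Z$ is piecewise Lipschitz and has bounded variation.

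Lipschitz functions have equal gradients almost everywhere on the set where they coincide. So (i), \eqref{picone} and \eqref{prof} give, almost everywhere,
\begin{equation}\label{bulk}
\sum_j1_{S_j}\fl(V_j)-\sum_i1_{H_i}\fl(\Phi_i)-1_\Omega\fl(u)\ge\dive Z .
\end{equation}

\emph{Jumps of $Z$.} The lines $x_i=0$ cause no jump. Indeed, $X_i$ vanishes there, and the order among the edges with $\Phi=1$ does not affect the earlier edges.

Consider a curve with unit normal $n$ across which two consecutive edges $i,k$ are interchanged, with $\Phi_i>\Phi_k$ on the side $+$ to which $n$ points. Then $(X_i-X_k)\cdot n\ge0$. The other values $M_l$ do not change, the sum $M_i^2+M_k^2$ is preserved by (i), and $M_i^+\le M_i^-$ by (ii). Therefore
\[
(Z^+-Z^-)\cdot n=\big((M_i^+)^2-(M_i^-)^2\big)(X_i-X_k)\cdot n\le0 .
\]
If several curves coincide, we pass from one order to the other by interchanges of consecutive edges, using each inverted pair once, and the same sign results.

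Finally, consider a point of the line $x_i=r$ which lies on no other line $x_k=r$. Any simultaneous interchange of other edges is treated first, as above. When we leave $H_i$, the edge $i$ moves ahead of all finite edges, and $V_{i-1},V_i$ become infinite. By (ii), $M_k^{\rm out}\ge M_k^{\rm in}$ for all other finite edges $k$ except the last. By \eqref{prof}, $X_k\cdot\nu_i\le\beta=X_i\cdot\nu_i$. Summing over these $k$ and using (i) on both sides of the line, we get
\begin{align*}
(Z^{\rm in}-Z^{\rm out})\cdot\nu_i&\ge\beta\big((M_i^{\rm in})^2-\Phi_i^2\big)+\beta\sum_k\big((M_k^{\rm in})^2-(M_k^{\rm out})^2\big)\\
&=\beta\Big(\sum_j1_{\partial S_j}V_j^2-\Phi_i^2-1_{\partial\Omega}u^2\Big).
\end{align*}

The distributional divergence of $Z$ has total mass zero. So its absolutely continuous part satisfies
\[
\int_{\R^2}\dive Z\ge\beta\sum_i\int_{\partial H_i}\Big(\sum_j1_{\partial S_j}V_j^2-\Phi_i^2-1_{\partial\Omega}u^2\Big).
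\]
Together with \eqref{bulk}, this is \eqref{goal}. \qed

\begin{thebibliography}{99}\small

\bibitem{afk} P.~R.~S. Antunes, P. Freitas, D. Krej\v{c}i\v{r}\'ik: Bounds and extremal domains for Robin eigenvalues with negative boundary parameter. Adv. Calc. Var. 10 (2017) 357--379.

\bibitem{bar} M. Bareket: On an isoperimetric inequality for the first eigenvalue of a boundary value problem. SIAM J. Math. Anal. 8 (1977) 280--287.

\bibitem{bon} T. Bonnesen: \"Uber das isoperimetrische Defizit ebener Figuren. Math. Ann. 91 (1924) 252--268.

\bibitem{bp} V. Bruneau, N. Popoff: On the negative spectrum of the Robin Laplacian in corner domains. Anal. PDE 9 (2016) 1259--1283.

\bibitem{nine} D. Bucur, G. Dai, V. Ferone, P. Freitas, R. Laugesen, V. Lotoreichik, C. Nitsch, C. Trombetti, L. Zhao: Isoperimetric inequalities for the first Robin eigenvalue with negative boundary parameter. arXiv:2612.34539.

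\bibitem{cc} Y. Chen, Z. Cheng: Monotonicity of the first Robin eigenvalue along regular polygons of fixed area or perimeter. arXiv:2611.38664.

\bibitem{cls} J. Clutterbuck, J. Larsen-Scott: Local spectral optimisation for Robin problems with negative boundary parameter on quadrilaterals. J. Math. Phys. 65 (2024).

\bibitem{dsz} G. Dai, Y. Sun, Y. Zhang: The sharp planar threshold in Bareket's conjecture. arXiv:2612.09325.

\bibitem{eh} H. Edelsbrunner, J. Harer: Computational topology. An introduction. Amer. Math. Soc., 2010.

\bibitem{fk} P. Freitas, D. Krej\v{c}i\v{r}\'ik: The first Robin eigenvalue with negative boundary parameter. Adv. Math. 280 (2015) 322--339.

\bibitem{gage} M.~E. Gage: An isoperimetric inequality with applications to curve shortening. Duke Math. J. 50 (1983) 1225--1229.

\bibitem{gkp} N. Gavitone, D. Krej\v{c}i\v{r}\'ik, G. Paoli: A reverse Faber--Krahn inequality for the Robin Laplacian with negative boundary parameter: small coupling in all dimensions. arXiv:2606.24341.

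\bibitem{gris} P. Grisvard: Elliptic problems in nonsmooth domains. Pitman, 1985.

\bibitem{hp} B. Helffer, K. Pankrashkin: Tunneling between corners for Robin Laplacians. J. London Math. Soc. 91 (2015) 225--248.

\bibitem{kh} M. Khalile: Spectral asymptotics for Robin Laplacians on polygonal domains. J. Math. Anal. Appl. 461 (2018) 1498--1543.

\bibitem{kl} M. Khalile, V. Lotoreichik: Spectral isoperimetric inequalities for Robin Laplacians on 2-manifolds and unbounded cones. arXiv:1909.10842.

\bibitem{klv} D. Krej\v{c}i\v{r}\'ik, V. Lotoreichik, T. Vu: Reverse isoperimetric inequality for the lowest Robin eigenvalue of a triangle. Appl. Math. Optim. 88 (2023).

\bibitem{lp} M. Levitin, L. Parnovski: On the principal eigenvalue of a Robin problem with a large parameter. Math. Nachr. 281 (2008) 272--281.

\bibitem{pv} K. Pankrashkin, M. Vogel: Asymptotics of Robin eigenvalues on sharp infinite cones. arXiv:2203.11093.

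\bibitem{ps} G. P\'olya, G. Szeg\H{o}: Isoperimetric inequalities in mathematical physics. Princeton Univ. Press, 1951.

\bibitem{zhao} L. Zhao: An isoperimetric inequality for the first Robin eigenvalue with a negative boundary parameter. arXiv:2612.01460.

\end{thebibliography}

\end{document}
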